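\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde{X}}
\begin{document}

\title{Failure of Pathwise Uniqueness for Autonomous Equations Driven by Fractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the known regularity exponents for strong solvability of autonomous equations driven by a fractional Brownian motion $B$ are optimal in every dimension $d\geq2$. For Hurst parameter $H>1/2$ we construct a uniformly elliptic matrix $\sigma$, H\"older continuous of every order below $1/(2H)$, such that $\dd X=\sigma(X)\dd B$ has no strong solution and pathwise uniqueness fails, whatever the initial point. This proves a conjecture of Matsuda and Mayorcas. For every $H\in(0,1)$ we obtain the same conclusions for $\dd X=b(X)\dd t+\dd B$, with a time independent drift of every regularity below $1-1/(2H)$. The proof combines pathwise Young estimates with conditional Gaussian averaging, and ends with the Yamada--Watanabe argument.
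\end{abstract}

\section{Introduction}

Let $B$ be a fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$, that is, a centered Gaussian process starting from zero whose components are independent and satisfy $\E|B^i_t-B^i_s|^2=|t-s|^{2H}$. Its paths are H\"older continuous of any order less than $H$, and for $H>1/2$ one can integrate against them in the sense of Young \cite{Young}. Equations driven by $B$ can therefore be solved one path at a time. The randomness of $B$, however, permits coefficients which are much less regular than the pathwise theory requires. Two cases have been studied in detail.

\begin{itemize}
\item[i)] For the additive equation
\begin{equation}
X_t=x+\int_0^t b(X_s)\dd s+B_t,\tag{A}
\end{equation}
strong existence and pathwise uniqueness hold if $b\in C^\gamma$ with $\gamma>1-\frac1{2H}$, where $b$ is a distribution if $\gamma<0$. This is due to Catellier and Gubinelli \cite{CG}, after the work of Zvonkin \cite{Zv} and Veretennikov \cite{Ver} on Brownian motion and of Nualart and Ouknine \cite{NO} on fBm. See also \cite{GG}.

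\item[ii)] For the multiplicative equation
\begin{equation}
X_t=x+\int_0^t\sigma(X_s)\dd B_s,\qquad H>\tfrac12,\tag{M}
\end{equation}
the pathwise theory gives uniqueness if $\sigma\in C^\gamma$ with $\gamma>\frac1H$ (see \cite{Lyons,NR}). Matsuda and Mayorcas \cite{MM} proved that $\gamma>\frac1{2H}$ is enough when $\sigma$ is uniformly elliptic. They conjectured that pathwise uniqueness fails in general for $\gamma<\frac1{2H}$.
\end{itemize}

Our purpose is to prove that neither exponent can be lowered. The counterexamples are explicit and planar, and they work for every initial point. For $H>1/2$ they miss the critical H\"older class only by a power of a logarithm. For $H=1/2$ we obtain a time independent drift, belonging to $C^\gamma$ for all $\gamma<0$, for which (A) has no strong solution. Such equations are weakly well posed \cite{FIR,BM}, and in dimension one they are strongly well posed \cite{BC}.

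The closest earlier result is due to Hess-Childs and Rowan \cite{HR}, who showed that the exponent in i) is sharp for drifts that are allowed to depend on time. This does not cover autonomous equations, because making time a coordinate destroys the nondegeneracy of the noise. For multiplicative noise, the vector fields in Davie's counterexamples \cite{Davie} depend on the driving path, and those of Barlow \cite{Barlow} concern It\^o equations of H\"older order below $1/2$. To our knowledge, optimality was open for (M), and for (A) with a time independent drift.

We start from the method of Guerra and Nualart \cite{GN} for equations driven by an fBm and an independent Brownian motion. They freeze the fBm and integrate against it pathwise, take conditional expectations over the other noise, localize the H\"older norms, and conclude by tightness and the Yamada--Watanabe theorem. Here there is only one noise, so we make this splitting inside it. On each short time interval we freeze all of $B$ except a Gaussian vector, or except one component, and we average over what is left. This gives a \emph{lower} bound for the distance between two solutions, and the Yamada--Watanabe argument is then used in the opposite direction.

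The mechanism is that a rapidly oscillating shear, sampled along $B$, acts on a pair of solutions like an incompressible Brownian flow. Related limit theorems are in \cite{KP,HL}. Such flows stretch distances \cite{BH}, and rough ones can split trajectories \cite{LR}. Separation through a sequence of shrinking scales is also the principle of \cite{HR}. We place the different scales in disjoint strips which accumulate at a line, so that a solution feels only one scale at a time.

Section 2 contains the construction and the main theorem. The estimates for oscillatory integrals are collected in Section 3. In Section 4 we prove that two nearby solutions separate when they cross the strips. In Section 5 we construct weak solutions and show that none of them is strong.

\section{Preliminaries}

Let $(\Omega,\F,P)$ be a probability space with a filtration $\{\F_t,t\in\R\}$ satisfying the usual conditions, and write $\E_s$ for the conditional expectation given $\F_s$. Let $W$ be a two-sided planar $\F_t$-Brownian motion: its increments before time $t$ are $\F_t$-measurable, and those after time $t$ are independent of $\F_t$. We take $B$ in the form of Mandelbrot and Van Ness \cite{MVN},
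\begin{equation}
B_t=c_H\int_{-\infty}^t\left((t-r)^{H-\frac12}-(-r)_+^{H-\frac12}\right)\dd W_r ,\label{mvn}
\end{equation}
and set $B_{s,t}=B_t-B_s$. The $\beta$-H\"older seminorm on an interval $J$ is denoted by $[f]_{\beta,J}$. For $\gamma<1$, $C^\gamma$ is the Besov space $B^\gamma_{\infty,\infty}(\R^2)$, which is the usual H\"older space when $\gamma>0$.

We write both equations as
\begin{equation}
X_t=x+B_t+\int_0^tu(X_s)\dd Z_s .\label{sde}
\end{equation}
In the following table $e$ is a unit vector and $e^\perp$ is its rotation by $\pi/2$.
\[
\begin{array}{c|c|c|c|c|c}
 & u & Z_t & Z^e_t & \gamma_* & R(t)\\ \hline
\text{(A)} & b & t & t & 1-\frac1{2H} & 1\\[2pt]
\text{(M)} & \sigma-I & B_t & e^\perp\cdot B_t & \frac1{2H} & H(2H-1)t^{2H-2}
\end{array}
\]
In both cases
\[
\kappa(\lambda):=\int_0^\infty \exp\left(-\tfrac12\lambda^2t^{2H}\right)R(t)\dd t=\kappa(1)\lambda^{2\gamma_*-2}.
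\]

Let us construct the coefficient. For integers $l\geq10$ put
\[
\mu_l=2^l,\qquad M_l=\lceil l^{5+4/H}\rceil,\qquad w_l=\frac1{20l^2},\qquad r_l=\frac1{\mu_l\sqrt{M_l}},
\]
and consider the periodic families of strips
\[
\Sigma_l(a)=\{x\in\R^2:\ \mathrm{dist}(x_1-1/l,\Z)\leq aw_l\}.
\]
Note that $\Sigma_l(6)\cap\Sigma_{l'}(2)=\emptyset$ for $l'\neq l$. Choose smooth functions $0\leq\chi_l\leq1$, equal to one on $\Sigma_l(1)$ and supported in $\Sigma_l(2)$, with $|\nabla^i\chi_l|\leq C_il^{2i}$. Let $\mathcal E=\{(\cos\frac{j\pi}4,\sin\frac{j\pi}4):j=0,1,2,3\}$ and define $v_l$ by
\[
v_l(x)\dd Z=\sum_{e\in\mathcal E}\sum_{n=1}^{M_l}a_{l,n}\cos(n\mu_l\,e\cdot x)\,e^\perp\dd Z^e,
\qquad
a_{l,n}^2=\frac{2\cdot4^{-M_l}\binom{2M_l}{M_l+n}}{l^2\mu_l^2\,\kappa(n\mu_l)} .
\]
Thus $v_l$ is a vector field in case (A) and a symmetric matrix in case (M). The coefficient is
\begin{equation}
u=\sum_{l\geq l_0}u_l,\qquad u_l=\chi_lv_l,\label{u}
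\end{equation}
where $l_0\geq10$ will be taken large. It is smooth outside the lines $x_1\in\Z$, and it vanishes unless $x_1\in\Z+[0,\frac15]$.

Since $a_{l,n}\leq Cl^C\mu_l^{-\gamma_*}$, we have
\begin{equation}
\|\nabla^iu_l\|_\infty\leq C_il^{C_i}\mu_l^{i-\gamma_*},\qquad
\|u_l\|_{C^\gamma}\leq C_\gamma l^{C_\gamma}\mu_l^{\gamma-\gamma_*}.\label{ul}
\end{equation}
For the second bound we have used that $\|\mathrm e^{\ii k\cdot x}\|_{C^\gamma}\leq C|k|^\gamma$ for $|k|\geq1$, and that smooth functions are multipliers on $C^\gamma$. Hence (\ref{u}) converges in $C^\gamma$ for all $\gamma<\gamma_*$.

\begin{definition}\label{def}
A solution on $[t_0,1]$ is a continuous adapted process $X$ such that
\[
X_t=X_{t_0}+B_{t_0,t}+\sum_{l\geq l_0}\psi^l_t,\qquad\psi^l_t=\int_{t_0}^tu_l(X_s)\dd Z_s,
\]
where the series converges uniformly in probability. In case (M) the paths of $X$ are required to be H\"older continuous of every order less than $H$. A weak solution of (\ref{sde}) is a solution on $[0,1]$ with $X_0=x$, on some filtered space as above. It is strong if it is adapted to the completed filtration of the increments of $W$. Pathwise uniqueness means that any two weak solutions with the same filtration and the same $W$ coincide.
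\end{definition}

For $H>1/2$ this is the usual notion of solution, with a Lebesgue or a Young integral. For $H\leq1/2$ it includes the regularized solutions of \cite{BC,BM}, for which convergence is required along every smooth approximation of $b$. Any solution adapted to the filtration of $B$ is strong in our sense. Our main result is the following.

\begin{theorem}\label{main}
Let $H\in(0,1)$ in case (A) and $H\in(\frac12,1)$ in case (M). There is a constant $q=q(H)$ such that, for every $\eta>0$ and all sufficiently large $l_0$, the coefficient (\ref{u}) has these properties.
\begin{enumerate}
\item It belongs to $C^\gamma$ for every $\gamma<\gamma_*$. If $H>\frac12$, then $\|u\|_\infty\leq\eta$ and
\[
|u(x)-u(y)|\leq\eta\,|x-y|^{\gamma_*}\log^q\left(\mathrm e+|x-y|^{-1}\right).
\]
\item For every $x\in\R^2$, Equation (\ref{sde}) has a weak solution.
\item For every $x\in\R^2$, Equation (\ref{sde}) has no strong solution, and pathwise uniqueness fails.
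\end{enumerate}
\end{theorem}

\noindent\textbf{Remark.} In case (M) the matrix $\sigma=I+u$ is symmetric and uniformly close to the identity, so the theorem proves the conjecture of \cite{MM}. Adding coordinates on which $u$ neither acts nor depends gives the same result in any dimension $d\geq2$. In dimension one, the change of variables $\int\dd x/\sigma$ gives uniqueness for elliptic Young equations. We make no claim about the endpoint $\gamma=\gamma_*$, nor about multiplicative noise with $H\leq1/2$.

\section{Integral estimates}

Fix a small number $0<\eps\leq\min(H/2,1/H-1)$ and put $\beta=H-\eps$. In case (M) we also require $\beta(1+\gamma_*)>1$, so that $\beta>1/2$. The time step attached to the index $l$ is
\[
\tau_l=\mu_l^{\eps-1/H}\leq\mu_l^{-1}.
\]
When $l$ is fixed we drop it from $\mu$, $\tau$, $M$, $w$ and $\Sigma$. Constants $C$ may depend on $H$, on $\eps$ and on the level of localization $N$ of Section 4, but not on $l$, $l_0$ or the solutions.

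We write $f\lesssim g$, or $f=O(g)$, if $|f|\leq C\mu^{C_0\eps}g$, where $C_0$ depends only on $H$. Powers of $l$ are absorbed in this notation. Only finitely many such bounds occur, and we take $\eps$ so small that $C_0\eps\leq1/8$ in all of them. Let $\tau_Z=\tau$ in case (A) and $\tau_Z=\tau^\beta$ in case (M). Then
\begin{equation}
\mu\tau^H=\mu^{\eps H},\quad\ \mu\tau^\beta\lesssim1,\quad\ \mu^{1-\gamma_*}\tau_Z\lesssim\tau^{1/2},\quad\ \|\nabla^iu_l\|_\infty\lesssim\mu^{i-\gamma_*}\ \ (i\leq4).\label{scales}
\end{equation}

On an interval $J$ of length at most $3\tau$ we use the submultiplicative norm $\|f\|_J=\sup_J|f|+\tau^\beta[f]_{\beta,J}$. For a function $G$ one has $\|G(f)\|_J\leq\|G\|_\infty+\|\nabla G\|_\infty\tau^\beta[f]_{\beta,J}$. For $s\in J$, Young's inequality gives
\begin{equation}
\left\|\int_s^\cdot f\,\dd Z\right\|_J\leq C\tau_Z\left(1+[B]_{\beta,J}\right)\|f\|_J .\label{young}
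\end{equation}

The first lemma splits $B$ into a part that will be frozen and an independent part. Fix a smooth function $\phi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{lemma}\label{split}
There is a constant $c_0>0$ such that for all $s\geq0$ and $\tau>0$ we can write
\[
B_t=B'_t+c_0\tau^H\phi\left(\frac{t-s}\tau\right)\xi ,
\]
where $\xi$ is a standard Gaussian vector independent of $\F_s\vee\sigma(B')$. Moreover, adding a constant vector times $\phi((\cdot-s)/\tau)$ to $B$ corresponds to a Cameron--Martin shift of $W$ which vanishes before time $s$.
\end{lemma}

\begin{proof}
Let $g(t)=c\int_0^t(t-r)^{\frac12-H}\phi''(r)\dd r$ for $t\geq0$, and $g(t)=0$ for $t<0$. By the semigroup property of fractional integrals we can choose $c$ so that
\[
c_H\int_0^t(t-r)^{H-\frac12}g(r)\dd r=\phi(t).
\]
Since $\int\phi''=0$, the function $g$ decays like $t^{-H-\frac12}$, so $g\in L^2$. Put $c_0=\|g\|_{L^2}^{-1}$ and $\xi=c_0\tau^{-1/2}\int g((r-s)/\tau)\dd W_r$. By (\ref{mvn}), the covariance matrix of $B_t$ and $\xi$ is $c_0\tau^H\phi((t-s)/\tau)I$. Thus $B'$ is the sum of an $\F_s$-measurable process and a Gaussian functional of the future increments of $W$ which is uncorrelated with $\xi$. Both assertions follow.
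\end{proof}

After time $s+\tau$ the vector $\xi$ translates $B$ and does not change its increments. Averaging over $\xi$ therefore replaces $u_l$ by $\bar u_l(x)=\E\,u_l(x+c_0\tau^H\xi)$.

\begin{lemma}\label{smooth}
For every $A>0$ and $i\leq2$ we have $\|\nabla^i\bar u_l\|_\infty\leq C_A\mu^{-A}$.
\end{lemma}

\begin{proof}
The function $\nabla^iu_l$ is a sum of at most $CM$ terms $f(x)\mathrm e^{\ii k\cdot x}$, where $|k|\geq\mu$ and $\|\nabla^jf\|_\infty\leq C_j\mu^Cl^{2j}$. We integrate by parts $m$ times in the Gaussian integral, in the direction of $k$. Each term is then bounded by $C_m\mu^Cl^{2m}(\mu\tau^H)^{-m}$. Since $\mu\tau^H=\mu^{\eps H}$, it suffices to take $m$ large.
\end{proof}

Let $\mathcal K$ be the set of wave vectors $k=\pm n\mu e$, with $e\in\mathcal E$ and $1\leq n\leq M$. For such a $k$ put $a_k=a_{l,n}/2$, $e_k=e^\perp$ and $Z^k=Z^e$, so that
\[
v_l(x)\dd Z=\sum_{k\in\mathcal K}a_k\mathrm e^{\ii k\cdot x}e_k\dd Z^k .
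\]
If $k,k'\in\mathcal K$ and $k'\neq-k$, then $|k+k'|\geq\mu/2$. We write $I_s=[s+2\tau,s+3\tau]$ and $\Theta=1+[B]_{\beta,[0,2]}$. The variable $\Theta$ has moments of all orders.

\begin{lemma}\label{second}
For $s\in[0,1]$ and $k,k'\in\mathcal K$, define
\[
Q^{k,k'}_s=\int_{I_s}\int_s^t\mathrm e^{\ii k\cdot B_{s,t}+\ii k'\cdot B_{s,r}}\dd Z^{k'}_r\dd Z^k_t .
\]
Then $|Q_s^{k,k'}|\lesssim\tau_Z^2\Theta^4$. If $k'\neq-k$, then $\E|\E_sQ_s^{k,k'}|\leq C_A\mu^{-A}$ for every $A>0$. Moreover,
\begin{equation}
\E\left|\E_sQ_s^{k,-k}-\tau\kappa(|k|)\right|\leq C\tau\kappa(|k|)\,\mu^{-\eps(1-H)}.\label{res}
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from (\ref{young}) and $\|\mathrm e^{\ii k\cdot B}\|_J\lesssim\Theta$. It also holds for the two pieces $Q'$ and $Q''$ obtained by restricting $r$ to $[s,s+\tau]$ and to $[s+\tau,t]$, respectively.

\textit{Step 1.-} Apply Lemma \ref{split} at time $s+\tau$. Then $Q'$ is the product of $\exp(\ii c_0\tau^Hk\cdot\xi)$ and a functional of $B'$, so that
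\[
\E|\E_sQ'|\leq\exp\left(-\tfrac12c_0^2\tau^{2H}|k|^2\right)\E|Q'|\leq C_A\mu^{-A}.
\]
Applying the lemma at time $s$, we get the same bound for $Q''$ with $k+k'$ in place of $k$. It remains to consider $Q''$ when $k'=-k$.

\textit{Step 2.-} For $t\geq s$ put $m_t=\E_sB_t$. By (\ref{mvn}), $m$ is smooth on $(s,\infty)$, and $\dot m_t$ is a Gaussian vector with $\E|\dot m_t|^2\leq C(t-s)^{2H-2}$. For $s+\tau\leq r<t$, the conditional variance $\nu(r,t)$ of a component of $B_{r,t}$ satisfies
\[
\nu(r,t)\geq c(t-r)^{2H},\qquad0\leq(t-r)^{2H}-\nu(r,t)\leq C\tau^{2H-2}(t-r)^2 .
\]
Given $\F_s$, the processes $k\cdot B$ and $Z^k$ are independent. Freezing $Z^k$ and averaging first over $k\cdot B$, we obtain
\[
\E_sQ''=\int_{I_s}\int_{s+\tau}^t\mathrm e^{\ii k\cdot(m_t-m_r)-\frac12|k|^2\nu(r,t)}\left(R(t-r)+R'(r,t)\right)\dd r\dd t .
\]
Here $R'=0$ in case (A). In case (M), $R'$ is the centered version of $(e_k\cdot\dot m_r)(e_k\cdot\dot m_t)$, and $\|R'\|_{L^2}\leq C\tau^{2H-2}$. In that case the formula is justified by mollifying $Z^k$ and passing to the limit with Young's inequality.

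Put $t-r=|k|^{-1/H}z$ and $\omega=(|k|\tau^H)^{-(1-H)/H}\leq\mu^{-\eps(1-H)}$. The exponential is bounded by $\exp(-cz^{2H})$, and it differs from $\exp(-z^{2H}/2)$ in $L^2$ by at most $C\omega(z+z^2)\exp(-cz^{2H})$. The contribution of $R'$ is at most
\[
C\tau\,\tau^{2H-2}|k|^{-1/H}=C\tau\kappa(|k|)\omega^2 .
\]
Finally, the range of $z$ contains $[0,\mu^\eps]$, so extending it to $[0,\infty)$ has a negligible cost. This proves (\ref{res}).
\end{proof}

\begin{proposition}\label{apriori}
Let $l_0$ be large. There exist $\beta'>1/2$ with $\beta'\geq\beta$, and $c,C>0$, such that every solution on $[t_0,1]$ satisfies
\[
\E\,[\psi^l]_{\beta',[t_0,1]}\leq C2^{-cl},\qquad l\geq l_0 .
\]
The same bound holds if $u$ is replaced by a partial sum of (\ref{u}).
\end{proposition}

\begin{proof}
In case (A) with $H>1/2$ take $\beta'=1$ and use (\ref{ul}). In case (M) take $\beta'=\beta$ and choose $\gamma<\gamma_*$ with $\beta(1+\gamma)>1$. Young's inequality gives
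\[
[\psi^l]_\beta\leq C\|u_l\|_{C^\gamma}\left(1+[X]_\beta^\gamma\right)[B]_\beta .
\]
Summing over $l$ and using $\gamma<1$ and $[X]_\beta<\infty$, we find $[X]_\beta\leq C\Theta^{1/(1-\gamma)}$. The claim now follows from (\ref{ul}).

Consider case (A) with $H\leq1/2$, and work first on the event $\{\Theta\leq\mu^\eps\}$. While $X$ is in $\Sigma(6)$, all the $\psi^{l'}$ with $l'\neq l$ are constant. So during a stay in $\Sigma(6)$ of duration at most $3\tau$, the process $X$ moves by at most $\mu^\eps(3\tau)^\beta+3\tau\|u_l\|_\infty\leq w$. There are therefore two possibilities for $t\in[s,s+3\tau]$. If $X_s\in\Sigma(4)$, then $X_t$ stays in $\Sigma(5)$ and $|X_t-X_s-B_{s,t}|\leq3\tau\|u_l\|_\infty$. Otherwise neither $X_t$ nor $X_s+B_{s,t}$ reaches $\Sigma(2)$. In both cases (\ref{scales}) yields
\[
\int_{I_s}u_l(X_t)\dd t=g_s+O(\mu^{-1}\tau),\qquad g_s:=\int_{I_s}u_l(X_s+B_{s,t})\dd t .
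\]

On the whole probability space, $g_s$ is $\F_{s+3\tau}$-measurable and $|g_s|\lesssim\mu^{-1}\tau^{1/2}$. By Lemmas \ref{split} and \ref{smooth}, $|\E_sg_s|\leq C\mu^{-1}\tau$. Let $t_0\leq r<t\leq1$, and sum over the points $s\in\tau\Z$ with $[s,s+3\tau]\subset[r,t]$. The centered variables $g_s-\E_sg_s$ form three sequences of martingale differences, to which we apply Burkholder's inequality. The part of $[r,t]$ that is left uncovered has length at most $\min(4\tau,t-r)$. On it, and on the event $\{\Theta>\mu^\eps\}$, whose probability is smaller than any power of $\mu^{-1}$, we use the bound on $\|u_l\|_\infty$. For every $p\geq2$ we obtain
\[
\|\psi^l_t-\psi^l_r\|_{L^p}\leq C_p\,\mu^{-1/2}(t-r)^{1/2}.
\]
We also have $|\psi^l_t-\psi^l_r|\leq C\mu^{1/(2H)}(t-r)$. Interpolating with weight $H/4$ on this second bound gives
\[
\|\psi^l_t-\psi^l_r\|_{L^p}\leq C_p\,\mu^{-1/4}(t-r)^{\frac12+\frac H8}.
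\]
Kolmogorov's criterion concludes the proof, with $\beta'=\frac12+\frac H{10}$.
\end{proof}

\section{Separation of solutions}

For $0<\rho\leq1$ let $V(y)=\log(\rho^2+|y|^2)$. Uniformly in $\rho$,
\begin{equation}
|\nabla^iV(y)|\leq C_i(\rho+|y|)^{-i},\qquad i\geq1 .\label{V}
\end{equation}
The average effect of $v_l$ on the difference of two solutions will be given by the operator
\[
\mathcal L_lV(y)=\sum_{k\in\mathcal K}a_k^2\,\kappa(|k|)\,|\mathrm e^{\ii k\cdot y}-1|^2(e_k\cdot\nabla)^2V(y).
\]
The amplitudes $a_{l,n}$ were chosen to make the next lemma true.

\begin{lemma}\label{lyap}
We have $\mathcal L_lV\geq-Cl^{-2}$ on $\R^2$, with $C$ independent of $\rho$. Moreover,
\[
\mathcal L_lV(y)\geq\frac{M_l}{3l^2}\,\frac{|y|^2}{\rho^2+|y|^2}\qquad\text{if }|y|\leq r_l .
\]
\end{lemma}

\begin{proof}
By the binomial formula, $\mathcal L_lV(y)=\sum_{e\in\mathcal E}\Gamma(e\cdot y)(e^\perp\cdot\nabla)^2V(y)$, where
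\[
\Gamma(p)=(l\mu)^{-2}\left(1-\cos^{2M}(\mu p/2)\right).
\]
If $|y|\geq\pi/\mu$, then $|\mathcal L_lV(y)|\leq Cl^{-2}$ by (\ref{V}).

The set $\mathcal E$ consists of two orthonormal bases. If $(p,p')$ are the coordinates of $y$ in one of them, its two vectors contribute
\[
\frac{2\rho^2(\Gamma(p)+\Gamma(p'))+2(\Gamma(p)-\Gamma(p'))(p^2-p'^2)}{(\rho^2+|y|^2)^2}.
\]
This is nonnegative for $|y|\leq\pi/\mu$, because $\Gamma$ is even and increases on $[0,\pi/\mu]$.

For $0\leq p\leq r_l$ we have $\cos^{2M-1}(\mu p/2)\geq3/4$, and hence $\Gamma'(p)\geq Mp/(3l^2)$. So for $|y|\leq r_l$ the numerator above is at least
\[
\frac M{3l^2}\left(\rho^2|y|^2+(p^2-p'^2)^2\right).
\]
The two bases differ by a rotation of angle $\pi/4$, so the two values of $(p^2-p'^2)^2$ add up to $|y|^4$. The second assertion follows.
\end{proof}

In the rest of this section $X$ and $\tX$ are solutions on $[\frac12,1]$ with the same filtration and the same $W$. Put $D=\tX-X$, $\Psi=X-B$ and $\widetilde\Psi=\tX-B$. Fix $N\geq1$ and define the stopping time
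\[
\zeta=\sup\left\{t\leq1:\ [B]_{\beta,[\frac12,t]}\leq N,\ \ [\Psi]_{\beta',[\frac12,t]}\leq1,\ \ [\widetilde\Psi]_{\beta',[\frac12,t]}\leq1\right\}.
\]
By continuity, the three bounds hold on $[\frac12,\zeta]$.

\begin{proposition}\label{log}
Let $l_0$ be large, depending only on $H$ and $N$. Let $\frac12\leq S\leq S'\leq1$ be stopping times such that $S'\leq\zeta$ on $\{S<S'\}$. Then, for all $j\geq l_0$ and $0<\rho\leq1$,
\[
1+\E\left[V(D_{S'})-V(D_S)\right]\geq\frac{M_j\tau_j}{3j^2}\,\E\sum_{s\in\tau_j\Z\cap[S,S')}\mathbf 1_{\{X_s\in\Sigma_j(1),\,|D_s|\leq r_j\}}\frac{|D_s|^2}{\rho^2+|D_s|^2}.
\]
\end{proposition}

\begin{proof}
We divide the argument into five steps. All the constants denoted by $C$, or implied by $\lesssim$, are independent of $\rho$.

\textit{Step 1.-} By Proposition \ref{apriori}, the series defining $D$ converges in the $\beta'$-H\"older norm, and $\beta'>1/2$. The chain rule for Young integrals gives
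\[
V(D_{S'})-V(D_S)=\sum_l\Delta_l([S,S']),\quad
\Delta_l(I)=\int_I\nabla V(D_t)\cdot\left(u_l(\tX_t)-u_l(X_t)\right)\dd Z_t .
\]
Since $[D]_{\beta',[S,S']}\leq2$, Young's inequality and Proposition \ref{apriori} show that, for fixed $\rho$, we may take expectations term by term.

Fix $l$. Put $\mathcal V(x,\tilde x)=V(\tilde x-x)$ and introduce the vector fields
\[
L_k=a_k\left(\mathrm e^{\ii k\cdot x}e_k\cdot\nabla_x+\mathrm e^{\ii k\cdot\tilde x}e_k\cdot\nabla_{\tilde x}\right),\qquad k\in\mathcal K .
\]
We have $L_k\mathcal V=a_k(\mathrm e^{\ii k\cdot\tilde x}-\mathrm e^{\ii k\cdot x})\,e_k\cdot\nabla V(\tilde x-x)$. Using (\ref{V}) and $e_k\cdot k=0$, we get
\begin{equation}
|L_{k'}L_k\mathcal V|\leq Ca_ka_{k'}|k|(|k|+|k'|),\qquad
\sum_k\kappa(|k|)L_{-k}L_k\mathcal V=\mathcal L_lV(\tilde x-x).\label{LL}
\end{equation}
For $s\in[\frac12,1]$ let $\mathcal N_s=\{|D_s|\leq\mu^{-1/4}\}$ and define
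\begin{align*}
G^1_s&=\int_{I_s}\nabla V(D_s)\cdot\left(u_l(\tX_s+B_{s,t})-u_l(X_s+B_{s,t})\right)\dd Z_t,\\
G^2_s&=\mathbf 1_{\mathcal N_s}\,\chi_l(X_s)^2\sum_{k,k'}(L_{k'}L_k\mathcal V)(X_s,\tX_s)\,Q^{k,k'}_s .
\end{align*}
Since $|y||\nabla V(y)|\leq2$, it follows from (\ref{scales}), (\ref{young}) and Lemma \ref{second} that
\begin{equation}
|G^1_s|+|G^2_s|\lesssim\tau^{1/2}\Theta^4 .\label{G}
\end{equation}

In the next two steps we prove the following pathwise estimates, for any interval $J=[s,s']\subset[S,S']$ with $s'\leq s+3\tau$:
\begin{equation}
|\Delta_l(J)|\lesssim\tau^{1/2},\qquad
\Delta_l(I_s)=G^1_s+G^2_s+O(\tau\mu^{-1/4})\quad\text{if }s'=s+3\tau .\label{exp}
\end{equation}
On $J$ the paths $B$, $X$ and $\tX$ move by at most $(N+1)(3\tau)^\beta\lesssim\mu^{-1}$. We take $l_0$ so large that this quantity and $\mu^{-1/4}$ are less than $w/2$.

\textit{Step 2.-} Suppose that $|D_s|>\mu^{-1/4}$, so that $G^2_s=0$. We have $\|D-D_s\|_J\leq C\tau^{1/2}\leq C\mu^{-1/2}$. Hence $|D|\geq\mu^{-1/4}/2$ on $J$, and
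\[
|\nabla V(D_s)|\leq C\mu^{1/4},\qquad\|\nabla V(D)-\nabla V(D_s)\|_J\leq C\mu^{1/2}\tau^{1/2}.
\]
By (\ref{scales}), $\tau_Z\|u_l(X)\|_J\lesssim\mu^{-1}\tau^{1/2}$, and likewise for $\tX$. This gives the first bound in (\ref{exp}). It also shows that replacing $\nabla V(D_t)$ by $\nabla V(D_s)$ in $\Delta_l(I_s)$ costs $O(\mu^{-1/2}\tau)$.

If $X_s\notin\Sigma(4)$, both $u_l(X_t)$ and $u_l(X_s+B_{s,t})$ vanish on $J$. If $X_s\in\Sigma(4)$, then only $\psi^l$ varies on $J$, so $\|\Psi-\Psi_s\|_J\lesssim\mu^{-1}\tau^{1/2}$ by (\ref{young}). In both cases
\[
\tau_Z\,\|u_l(X)-u_l(X_s+B_{s,\cdot})\|_J\lesssim\tau_Z\,\mu^{1-\gamma_*}\mu^{-1}\tau^{1/2}\lesssim\mu^{-1}\tau .
\]
The same is true for $\tX$, and (\ref{exp}) follows.

\textit{Step 3.-} Suppose that $|D_s|\leq\mu^{-1/4}$. If $X_s\notin\Sigma(4)$, all the terms in (\ref{exp}) vanish. Otherwise both solutions stay in $\Sigma(5)$, where $u=u_l$. Put $\delta=\min(\rho+|D_s|,\mu^{-1})$ and
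\[
h_t=\mu B_{s,t},\qquad Y_t=\left(\mu(\Psi_t-\Psi_s),\ \delta^{-1}(D_t-D_s)\right).
\]
For $h\in\R^2$ and $Y=(y,z)\in\R^4$ write $x=X_s+(h+y)/\mu$ and $d=D_s+\delta z$, and set
\begin{align*}
U(h,Y)&=\left(\mu u_l(x),\ \delta^{-1}(u_l(x+d)-u_l(x))\right),\\
F(h,Y)&=\nabla V(d)\cdot\left(u_l(x+d)-u_l(x)\right).
\end{align*}
Then $\dd Y=U(h,Y)\dd Z$ on $J$, and $\Delta_l(I)=\int_IF(h_t,Y_t)\dd Z_t$ for $I\subset J$.

In the region $|z|\leq1/2$ we have $\rho+|d|\geq\delta/2$ and $\min(\mu^{-1},|d|)\leq2\delta$. Since $\mu\delta\leq1$, (\ref{scales}) and (\ref{V}) show that in this region
\begin{equation}
\text{$U$, $F$ and their derivatives up to order three are }O(\mu^{1-\gamma_*}).\label{UF}
\end{equation}
Also $\|h\|_J\lesssim1$. On any interval $J'=[s,t]\subset J$ where $|z|\leq1/2$ along $Y$, (\ref{young}) gives
\[
\|Y\|_{J'}\lesssim\tau^{1/2}(1+\|Y\|_{J'}).
\]
The norm is finite and $l$ is large, so $\|Y\|_{J'}\lesssim\tau^{1/2}$, which is less than $1/4$. By continuity we may take $J'=J$. The first bound in (\ref{exp}) follows from this and (\ref{UF}).

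Taylor's formula now gives, with remainders in the norm $\|\cdot\|_J$,
\begin{align*}
Y_t&=\int_s^tU(h_r,0)\dd Z_r+O(\tau),\\
F(h_t,Y_t)&=F(h_t,0)+\partial_YF(h_t,0)Y_t+O(\mu^{1-\gamma_*}\tau).
\end{align*}
Consequently,
\[
\Delta_l(I_s)=G^1_s+\int_{I_s}\partial_YF(h_t,0)\left(\int_s^tU(h_r,0)\dd Z_r\right)\dd Z_t+O(\tau^{3/2}).
\]
The double integral involves $u_l$ only within distance $O(\mu^{-1/4})$ of $X_s$. There, the derivatives of order $i\leq4$ of $u_l-\chi_l(X_s)v_l$ are $O(\mu^{-1/4}\mu^{i-\gamma_*})$. As $U$ and $F$ are linear in $u_l$, replacing $u_l$ by $\chi_l(X_s)v_l$ in the double integral costs $O(\tau\mu^{-1/4})$. After this replacement the double integral is exactly $G^2_s$, because translating $x$ and $\tilde x$ by $B_{s,t}$ multiplies the coefficients of $L_k$ by $\mathrm e^{\ii k\cdot B_{s,t}}$. This proves (\ref{exp}).

\textit{Step 4.-} We now average. In $G^1_s$ we freeze $\F_s$ and the process $B'$ of Lemma \ref{split}. The integral over $\xi$ replaces $u_l$ by $\bar u_l$, so Lemma \ref{smooth} and (\ref{young}) give $\E|\E_sG^1_s|\leq C\tau\mu^{-1}$.

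For $G^2_s$ we use Lemma \ref{second}, (\ref{LL}) and the bound $\sum_ka_k^2\kappa(|k|)|k|^2\leq CM^2$. Altogether,
\begin{equation}
\E\left|\E_s(G^1_s+G^2_s)-\tau\mathbf 1_{\mathcal N_s}\chi_l(X_s)^2\mathcal L_lV(D_s)\right|\leq C\tau M^2\mu^{-\eps(1-H)}.\label{mean}
\end{equation}

\textit{Step 5.-} Let $\mathcal S_l=\tau\Z\cap[S,S')$. The intervals $I_s$ with $s\in\mathcal S_l$ and $s+3\tau\leq S'$ cover $[S,S']$, apart from at most two intervals of length at most $3\tau$. At most three points of $\mathcal S_l$ satisfy $s+3\tau>S'$. By (\ref{G}) and (\ref{exp}),
\[
\Delta_l([S,S'])=\sum_{s\in\mathcal S_l}(G^1_s+G^2_s)+O(\mu^{-1/4}\Theta^4).
\]
The event $\{s\in\mathcal S_l\}$ belongs to $\F_s$, so (\ref{mean}) implies
\[
\E\,\Delta_l([S,S'])\geq\tau\,\E\sum_{s\in\mathcal S_l}\mathbf 1_{\mathcal N_s}\chi_l(X_s)^2\mathcal L_lV(D_s)-C\mu^{-1/8}-CM^2\mu^{-\eps(1-H)}.
\]
We apply the second bound of Lemma \ref{lyap} when $l=j$, $X_s\in\Sigma_j(1)$ and $|D_s|\leq r_j$, and the first bound in all other cases. The negative terms are summable in $l$, and their sum over $l\geq l_0$ is at least $-1$ if $l_0$ is large.
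\end{proof}

The bound in the next theorem does not depend on the initial distance between the solutions.

\begin{theorem}\label{sep}\textbf{(Separation)}
Let $l_0$ be large, depending only on $H$ and $N$. For $m\in\Z$ and $n\geq l_0$ consider the event
\[
\Omega_0=\left\{|D_{1/2}|=r_{n+1},\ \ X^1_{1/2}\leq m,\ \ X^1_1\geq m+\tfrac12,\ \ \zeta=1\right\}.
\]
Then, with $C$ depending only on $H$ and $N$,
\[
P\left(\Omega_0\cap\left\{\sup\nolimits_{[\frac12,1]}|D|<r_{l_0}\right\}\right)\leq\frac C{l_0}.
\]
\end{theorem}

\begin{proof}
Let $\theta_j$ be the first time after $\frac12$ at which $X^1=m+1/j$, and let $T_j$ be the first time after $\frac12$ at which $|D|\geq r_j$. Put $t_j=(w_j/(N+1))^{1/\beta}$, so that $t_j\geq cj^{-4/H}$.

On $\Omega_0$ the path $X$ moves by at most $w_j$ in time $t_j$. It therefore stays in $\Sigma_j(1)$ during $[\theta_j,\theta_j+t_j]$, and
\[
\theta_{j+1}+t_{j+1}<\theta_j<\theta_j+t_j<1,\qquad j\geq l_0 .
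\]
Let $A_j=\{T_j\leq\theta_j+t_j\}$. Since $\Omega_0\subset A_{n+1}$, it is enough to prove that
\begin{equation}
P(\Omega_0\cap A_{j+1}\setminus A_j)\leq Cj^{-2},\qquad l_0\leq j\leq n .\label{stage}
\end{equation}

Take $\rho<r_{j+1}$, and let $T$ be the first time after $T_{j+1}$ at which $|D|\leq\rho$. On the event
\[
\Lambda=\{|D_{1/2}|=r_{n+1},\ T_{j+1}<\zeta\}\in\F_{T_{j+1}}
\]
put $S=T_{j+1}$ and $S'=T_j\wedge T\wedge\zeta$. Outside $\Lambda$ put $S=S'=1$. On $\Lambda$ we have $V(D_S)\geq2\log r_{j+1}\geq-Cj$ and $V(D_{S'})\leq0$. Moreover, $V(D_{S'})=\log(2\rho^2)$ on $\Lambda_1=\Lambda\cap\{S'=T\}$.

Let $\Lambda_2=(\Omega_0\cap A_{j+1})\setminus(A_j\cup\Lambda_1)$. On this event $\Lambda$ holds and $[\theta_j,\theta_j+t_j)\subset[S,S')$. This interval contains at least $t_j/(2\tau_j)$ points of $\tau_j\Z$, and at each of them $X\in\Sigma_j(1)$ and $\rho\leq|D|\leq r_j$. Proposition \ref{log} gives
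\[
\log\left(\frac1{2\rho^2}\right)P(\Lambda_1)+\frac{M_jt_j}{12j^2}\,P(\Lambda_2)\leq Cj+1 .
\]
Choose $\rho$ so small that the first coefficient exceeds the second. Then
\[
P(\Lambda_1)+P(\Lambda_2)\leq\frac{Cj^3}{M_jt_j}\leq Cj^{-2},
\]
which implies (\ref{stage}).
\end{proof}

\section{Weak and strong solutions}

\begin{theorem}\label{weak}
If $l_0$ is large, Equation (\ref{sde}) has a weak solution for every $x\in\R^2$.
\end{theorem}

\begin{proof}
Let $X^n$ be the strong solution for the smooth coefficient $\sum_{l_0\leq l\leq n}u_l$. Choose $\beta''<\beta$, with $\beta''(1+\gamma_*)>1$ in case (M). By Proposition \ref{apriori}, the laws of $(X^n,B,W)$ are tight, when the first two components are viewed in the separable little H\"older space of order $\beta''$ and the third in the space of continuous functions. By the Skorokhod representation theorem we may assume that a subsequence converges almost surely to some $(X,B,W)$.

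Relation (\ref{mvn}) is preserved, because the law of $(B,W)$ is fixed. The independence of the future increments of $W$ from the past of $(X,W)$ is also preserved. So $W$ is a Brownian motion for the usual augmentation of the filtration of $X$ and the increments of $W$.

Each $\psi^l$ is a continuous functional of $(X,B)$ in the above topology. Proposition \ref{apriori} and Fatou's lemma give
\[
\E\sup_{t\leq1}\left|X_t-x-B_t-\sum_{l_0\leq l\leq L}\psi^l_t\right|\leq C2^{-cL},
\]
so the equation holds. In case (M) it is a Young equation, and therefore $X$ has the same H\"older regularity as $B$.
\end{proof}

\begin{theorem}\label{nostrong}
If $l_0$ is large, there is no $x\in\R^2$ for which Equation (\ref{sde}) has a strong solution.
\end{theorem}

\begin{proof}
\textit{Step 1.-} We first choose the constants. Given $x$, put $m=\lfloor x_1\rfloor+1$ and
\[
\Omega_1=\left\{|x_1+B^1_t-m+\tfrac12|<\tfrac18\ \text{ for }t\in[\tfrac14,\tfrac12],\quad x_1+B^1_1>m+1\right\}.
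\]
The law of fBm has full support among continuous paths starting from zero. Hence $P(\Omega_1)$ is a positive, lower semicontinuous function of $x_1-m\in[-1,0]$, and it is bounded below by some $p_0>0$.

Choose $N$ such that $P([B]_{\beta,[0,1]}>N)\leq p_0/4$. Then choose $l_0$ so large that the bound in Theorem \ref{sep} is at most $p_0/4$, and that every solution on an interval $[t_0,1]$ satisfies
\begin{equation}
P\left(\sum\nolimits_l[\psi^l]_{\beta',[t_0,1]}>\tfrac18\right)\leq\frac{p_0}8 .\label{small}
\end{equation}
This is possible by Proposition \ref{apriori}. None of these choices depends on $x$.

\textit{Step 2.-} Suppose that $X=\Phi(W)$ is a strong solution starting from $x$. By Lemma \ref{split}, there is a Cameron--Martin path $g$, vanishing before time $\frac14$, such that replacing $W$ by $W+r_{n+1}g$ replaces $B$ by
\[
B^n_t=B_t+r_{n+1}\,\phi(4t-1)\,(0,1).
\]
Put $\tX^n=\Phi(W+r_{n+1}g)$. The laws of $W$ and of its shift are equivalent. Thus $\tX^n$ is adapted, solves the equation driven by $B^n$, and equals $X$ on $[0,\frac14]$. After time $\frac12$ the paths $B^n$ and $B$ have the same increments, so $\tX^n$ is a solution on $[\frac12,1]$ in the sense of Definition \ref{def}.

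The Cameron--Martin densities of these shifts are bounded in $L^2$, and $r_{n+1}\to0$. Approximating $\Phi$ in probability by continuous maps, we deduce that
\begin{equation}
\sup_{t\leq1}|\tX^n_t-X_t|\longrightarrow0\quad\text{in probability.}\label{cont}
\end{equation}

\textit{Step 3.-} Consider the event on which $\Omega_1$ holds, $[B]_{\beta,[0,1]}\leq N$, and the sum in (\ref{small}) is at most $\frac18$, both for $X$ on $[0,1]$ and for $\tX^n$ on $[\frac12,1]$. It has probability at least $p_0/2$. On it, $\zeta=1$ for the pair $(X,\tX^n)$, and $|X-x-B|\leq\frac18$. In particular $X^1_1\geq m+\frac12$, and $X^1_t\in[m-\frac34,m-\frac14]$ for $t\in[\frac14,\frac12]$.

All the $u_l$ vanish in a neighborhood of this strip, and the shift does not affect the first coordinate. Therefore $X$ and $\tX^n$ follow $B$ and $B^n$ exactly on $[\frac14,\frac12]$, and $|\tX^n_{1/2}-X_{1/2}|=r_{n+1}$. So our event is contained in the event $\Omega_0$ of Theorem \ref{sep}. We conclude that
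\[
P\left(\sup_{t\leq1}|\tX^n_t-X_t|\geq r_{l_0}\right)\geq\frac{p_0}4\qquad\text{for all }n\geq l_0,
\]
which contradicts (\ref{cont}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The convergence of (\ref{u}) in $C^\gamma$ was noted in Section 2. If $H>1/2$, then $0<\gamma_*<1$, and (\ref{ul}) gives $\|u\|_\infty\leq Cl_0^C2^{-l_0\gamma_*}$ and
\[
|u(x)-u(y)|\leq C\sum_{l\geq l_0}l^C2^{-l\gamma_*}\min\left(1,2^l|x-y|\right).
\]
Splitting the sum where $2^l|x-y|=1$, we bound it by
\[
Cl_0^{-1}|x-y|^{\gamma_*}\log^q\left(\mathrm e+|x-y|^{-1}\right)
\]
for a suitable $q=q(H)$. This proves the first assertion. The second assertion is Theorem \ref{weak}, and the absence of strong solutions is Theorem \ref{nostrong}.

Finally, take any weak solution and let $X$ and $\tX$ be two copies of it which are conditionally independent given $W$. By the construction of Yamada and Watanabe \cite{YW} (see also \cite{Kurtz}), $W$ is a Brownian motion for the joint filtration. Both copies are solutions, since the equation depends only on the joint law of the solution and the noise. If $X=\tX$ almost surely, the conditional law of $X$ given $W$ would be a Dirac mass. The conditional law of the path of $X$ up to time $t$ depends only on the increments of $W$ before $t$, so $X$ would then be a strong solution. By Theorem \ref{nostrong} this is impossible, and pathwise uniqueness fails.
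\end{proof}

\end{document}
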